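\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Roman{part}}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\br}{\mathbf{r}}

\begin{document}

\title{A short proof of Fourier uniformity beyond the exponent $2/5$}
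\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Pilatte's theorem that the Liouville function satisfies
$$\sum_{X\le x<2X}\sup_{\alpha\in\R/\Z}\bigg|\sum_{x\le n<x+H}\lambda(n)e(n\alpha)\bigg|=o(HX)$$
for $H\ge\exp((\log X)^{2/5+\eps})$, and of its quantitative form for general multiplicative functions. The proof also works with $1/3$ in place of $2/5$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction}

\section{Introduction}

\subsection{The Fourier uniformity conjecture}
The Liouville function $\lambda$ is the completely multiplicative function equal to $-1$ at every prime. Matomäki and Radziwi{\l}{\l}~\cite{MR} showed that its mean is small on almost all intervals of length $H$, as soon as $H\to\infty$. This cancellation should survive a twist by a linear phase, even one chosen separately on each interval. Put
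$$U(f;X,H):=\frac1{HX}\sum_{X\le x<2X}\sup_{\alpha\in\R/\Z}\bigg|\sum_{x\le n<x+H}f(n)e(n\alpha)\bigg|.$$

\begin{conjecture}[Fourier uniformity conjecture]
If $H=H(X)\to\infty$, then $U(\lambda;X,H)\to0$ as $X\to\infty$.
\end{conjecture}

The case $H\ge X^{\eps}$ is due to Matomäki, Radziwi{\l}{\l} and Tao~\cite{MRT2}; see also Walsh~\cite{W1}. The range $H\ge\exp((\log X)^{\theta+\eps})$ was then reached with $\theta=5/8$ by Matomäki, Radziwi{\l}{\l}, Tao, Teräväinen and Ziegler~\cite{MRTTZ}, with $\theta=1/2$ by Walsh~\cite{W2}, and with $\theta=2/5$ by Pilatte~\cite{Pil}. We give a much shorter proof of the last result, in a wider range.

\begin{theorem}\label{thm:main}
Let $\eps>0$. If $H=H(X)\ge\exp((\log X)^{1/3+\eps})$, then $U(\lambda;X,H)\to0$ as $X\to\infty$.
\end{theorem}

Under the Generalised Riemann Hypothesis, Walsh~\cite{W3} treated $H\ge(\log X)^{\psi(X)}$ for any $\psi(X)\to\infty$. Recent preprints announce a zero-free half-plane for Dirichlet $L$-functions~\cite{OAI}, and GRH itself (see~\cite{Liu}). We have not checked them and do not use them. Together with~\cite{W3}, GRH gives a much wider range than Theorem~\ref{thm:main}, so we claim no record. That route needs Walsh's iterative argument in addition to GRH, whereas ours needs only classical estimates.

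\subsection{Relation to Chowla's conjecture}
Tao~\cite{Tao} proved that the logarithmically averaged Chowla conjecture is equivalent to a version of the conjecture above in which nilsequences replace linear phases. For this purpose it would suffice to treat $H\ge(\log X)^\eps$ for every $\eps>0$ \cite[Proposition~1.7]{MRTTZ}. We consider only linear phases, and obtain no new case of Chowla's conjecture.

\subsection{Overview of the proof and comparison with previous work}
The outer strategy is that of~\cite{MRT2}. Suppose that $f$ has many large local Fourier coefficients. By multiplicativity, a large coefficient at position $x$ and frequency $\alpha$ usually produces another at $(x/p,p\alpha)$, for primes $p$ of some size $P$. One wants to deduce that many of the frequencies have the form $a/q+T/x$. Following Walsh~\cite{W1,W3}, one does this by \emph{lifting} the frequencies, that is, by dividing them consistently by a large integer $R$.

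In~\cite{W3,Pil} the lift is built one prime at a time, and an expansion estimate stops the set of points from becoming too small along the way. In~\cite{Pil}, each step rests on a structure theorem for clusters of approximate relations, and the argument ends with a power-saving Matomäki--Radziwi{\l}{\l} theorem for large moduli. Three changes remove these ingredients.

\emph{Exact relations.} We work with the measurable set of all $(x,\alpha)$ at which the local Fourier transform is large. The maps $(x,\alpha)\mapsto(x/p,p\alpha)$ commute exactly, so no errors accumulate.

\emph{A single lift.} We attach to each point a probability measure on its lifts by primes, weighting each lift by a logarithmic function of its popularity. For many pairs of related points these measures have Hellinger affinity $1-(\log P)^{-2+o(1)}$. Affinity is multiplicative under products, so we can lift by $k\asymp\log X/\log P$ primes at once if $k\le(\log P)^{2-\eps}$. This is the source of the exponent $1/3$.

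\emph{A structured set of any size.} We obtain the formula $a/q+T/x$ on a set with many internal relations, but with no lower bound on its measure. None is needed. The relations force a certain operator to have large norm, and Schur's test bounds that norm in terms of \emph{long} exponential sums of $f$.

Several ingredients are borrowed. The Chinese remainder theorem was used to build a large modulus in~\cite{MRT2}. Lemma~\ref{lem:crt} is a form of Walsh's contagion lemmas~\cite{W1}, and Lemma~\ref{lem:collision} is an averaged form of his parallel rigidity~\cite{W3}. The logarithmic weight is a continuous substitute for the chain of nearly $\log P$ sets in Pilatte's local structure theorem, and Section~\ref{sec:top} adapts the path counting of \cite[Section~4]{Pil}. The use of Hellinger distance to control products comes from the theory of parallel repetition~\cite{Raz,BHHRRS}. Extracting two large primes by Ramaré's identity, to bound a Dirichlet polynomial in $L^1$ on a small set, is an idea from~\cite{MRII}; see also~\cite{MRTTZ} and \cite[Appendix~C]{Pil}. No result on multiplicative functions in short intervals is assumed.

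We prove the following general statement.

\begin{theorem}[Fourier uniformity estimate]\label{thm:general}
There is an absolute constant $C_0\ge1$ with the following property. Let $0<\eps\le1/2$, let $X$ be large in terms of $\eps$, and let
$$\exp((\log X)^{1/3+\eps})\le H\le X,\qquad C_0(\eps\log\log X)^{-1/2}\le\delta\le 1/2.$$
If $f$ is a $1$-bounded multiplicative function with $U(f;X,H)\ge\delta$, then
\begin{equation}\label{eq:pretend}
\sum_{p\le X}\frac{1-\operatorname{Re}(f(p)\chi(p)p^{it})}{p}\ll\log\delta^{-1}
\end{equation}
for some Dirichlet character $\chi$ of modulus at most $\delta^{-O(1)}$ and some real $t$ with $|t|\le\delta^{-O(1)}X^2/H^2$.
\end{theorem}

The case $\eps=1/15$ contains \cite[Theorem~1.3]{Pil}, with the same saving.

\subsection{Notation}
We write $e(\alpha)=e^{2\pi i\alpha}$, and $\|\alpha\|$ for the distance from $\alpha$ to $\Z$. The measure of a set $A$ is $|A|$, and $\EE$ denotes an average over a finite set. Implied constants are absolute and do not depend on $C_0$. All sets and functions we construct are Borel.

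\section{Definitions and reductions}

This section states four results and deduces Theorems~\ref{thm:main} and~\ref{thm:general} from them. Fix $f,\eps,X,H,\delta$ as in Theorem~\ref{thm:general}. By decreasing $\delta$, we may assume that it is less than a small absolute constant.

\begin{definition}[Global parameters]
Let $\eta:=(\log\log X)^{-10}$, $M:=\log X$ and $Y:=X/(\delta^2H)$. The scale $P$, to be chosen in Proposition~\ref{prop:setup}, satisfies
\begin{equation}\label{eq:Prange}
(\log X)^{1/3+\eps/3}\le\log P\le(\log X)^{1/3+\eps/2}.
\end{equation}
Let $\PP$ be the set of primes in $(P,2P]$, let $N:=\#\PP$, and let $\Lambda:=\eta\log P$.
\end{definition}

We use without comment that $N\asymp P/\log P$, that $\eta\le\delta^{20}$, and that for each fixed $C$,
$$(\log X)^C\le P^{\eta},\qquad P^C(\log X)^{C\log X/\log P}\le X^{\eta}.$$
The exponent $1/3$ is needed only for the estimate
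\begin{equation}\label{eq:third}
\log X/\log P=o(\Lambda^2).
\end{equation}

\subsection{Configurations and lifts}
Give $\Omega:=\R_{>0}\times\R/\Z$ the measure $dx\,d\alpha$. Positive integers act on $\Omega$ by
$$n(x,\alpha):=(x/n,\,n\alpha).$$
We call $\alpha$ the \emph{frequency} of $(x,\alpha)$, and write $(x,\alpha)+\beta:=(x,\alpha+\beta)$. An \emph{$n$-lift} of $\omega\in\Omega$ is a point $\xi$ with $n\xi=\omega$. Every point has $n$ such lifts, and for $h\ge0$,
\begin{equation}\label{eq:unfold}
\int_\Omega\sum_{n\xi=\omega}h(\xi)\,d\omega=\int_\Omega h(\xi)\,d\xi.
\end{equation}
If $(p,n)=1$, then $\xi\mapsto p\xi$ is a bijection from the $n$-lifts of $\omega$ to those of $p\omega$.

For $A,B\subset\Omega$, an \emph{edge} of $(A,B)$ is a pair $(\omega,p)\in A\times\PP$ with $p\omega\in B$. It joins $\omega$ to $p\omega$ and has \emph{label} $p$. Sets of edges are measured using the uniform probability measure on $\PP$. A \emph{cell} is an interval of the form $[x_0,(1+1/X)x_0]$.

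\begin{definition}[Configuration]\label{def:config}
A \emph{configuration} is a pair $(A,B)$ of disjoint subsets of $[X^{2/3},3X]\times\R/\Z$, with union $S$, such that:
\begin{enumerate}[label=(\roman*)]
\item above any cell, the frequencies of $S$ are covered by at most $M$ arcs of length $P^{-10}$;
\item $0<|B|\le32|A|$;
\item each $\omega\in A$ has $p\omega\in B$ for at least half of the primes $p\in\PP$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:crt}
Let $R$ be a product of distinct primes of $\PP$. If $\|(R/r)\alpha\|\le P^{-2}$ for every prime $r\mid R$, then $\|\alpha\|\le1/(2R)$.
\end{lemma}

\begin{proof}
Write $R\alpha=b+\theta$ with $b\in\Z$ and $|\theta|\le1/2$. If $r\nmid b$, then $\|(b+\theta)/r\|\ge1/(2r)>P^{-2}$. Hence $R\mid b$.
\end{proof}

\subsection{Local relations}
Let $\QQ$ be the set of primes in $(X^{\delta^2},X^{1/10}]$, and let $\nu(n)$ count the prime factors of $n$ in $\QQ$, with multiplicity. We replace $f$ by
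\begin{equation}\label{eq:g}
g(n):=\sum_{\substack{n=\ell_1\ell_2m\\ \ell_1,\ell_2\in\QQ}}\frac{f(\ell_1)f(\ell_2)f(m)}{(\nu(m)+1)(\nu(m)+2)}.
\end{equation}
There are at most $\nu(n)(\nu(n)-1)$ terms, and this number is the denominator of each. So $g(n)$, and any subsum of it, is $1$-bounded. Moreover $g(n)=f(n)$ if $\nu(n)\ge2$ and no prime of $\QQ$ divides $n$ twice. For primes $p\notin\QQ$ with $p\nmid n$, we have $g(pn)=f(p)g(n)$.

Fix a smooth $W\ge0$ supported on $[1,1+1/Y]$, with $\int W(y)y^{-2}dy=1$ and $W^{(j)}\ll Y^{j+1}$ for $0\le j\le2$. Define the local Fourier transform
$$F(x,\alpha):=\sum_n\frac{g(n)}nW\Big(\frac nx\Big)e(n\alpha).$$
For $x\ge Y$, the sum runs over $O(x/Y)$ consecutive integers, and
\begin{equation}\label{eq:Fbounds}
F\ll1,\qquad\partial_xF\ll Y/x,\qquad\int_0^1|F(x,\alpha)|^2d\alpha\ll Y/x.
\end{equation}

\begin{proposition}[Existence of local relations]\label{prop:setup}
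There are $P$ as in \eqref{eq:Prange}, $Z\in[2PXH^{-1/3},X]$, $\tau\gg\delta^3$, and a configuration $(A,B)$ with $A\subset[Z,3Z]\times\R/\Z$, such that every $\omega\in A$ satisfies
\begin{equation}\label{eq:elliott}
|F(\omega)|\ge\tau\qquad\text{and}\qquad\EE_{p\in\PP}|f(p)F(p\omega)-F(\omega)|\ll\tau/C_0.
\end{equation}
\end{proposition}

This variant of Elliott's inequality is proved in Section~\ref{sec:setup}.

\subsection{Local structure theorem}
The next theorem provides random lifts that almost agree along many edges. It is proved in Section~\ref{sec:local}.

\begin{theorem}[Local structure theorem]\label{thm:local}
Let $(A,B)$ be a configuration. There are a set $\RR\subset\Omega$ and, for each $\omega\in S$, a measure $\pi_\omega$ of mass at most $1$ on $\{\xi\in\RR:r\xi=\omega\text{ for some }r\in\PP\}$, with the following properties.
\begin{enumerate}[label=\textup{(\Roman*)}]
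\item Above any cell, the frequencies of $\RR$ are covered by at most $P^{3\eta}$ arcs of length $P^{-2}$.
\item There is a set of edges $(\omega,p)$, of measure at least $|A|/4$, for which
$$\sum_{r\in\PP\setminus\{p\}}\ \sum_{r\xi=\omega}\sqrt{\pi_\omega(\xi)\,\pi_{p\omega}(p\xi)}\ge1-O(\Lambda^{-2}),$$
and for which $\pi_{p\omega}$ gives mass at most $P^{-1/2}$ to the set of $r$-lifts of $p\omega$, for each $r\in\PP$.
\end{enumerate}
\end{theorem}

\subsection{Global structure theorem}
Let $\Gamma_q:=\R_{>0}\times(\Z/q\Z)^\times$, with the Haar measure that is $dx/x$ times the uniform probability measure. A prime $p\nmid q$ acts on $\Gamma_q$ by the translation $p(x,a):=(x/p,pa)$. For a $1$-bounded function $h$, define
$$D_hu(\gamma):=\frac1N\sum_{p\in\PP,\ p\nmid q}h(p)\,u(p^{-1}\gamma).$$
An \emph{orbit map} is a map $\iota:\Gamma_q\to\Omega$ of the form
$$\iota(x,a)=\Big(x,\ \frac{Ra}q+\frac Tx\Big),\qquad\text{where }q\le X^{11\eta},\ R\in\Z,\ |T|\le X^3.$$
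It satisfies $\iota(p\gamma)=p\,\iota(\gamma)$ for $p\nmid q$.

\begin{theorem}[Global structure theorem]\label{thm:global}
For every configuration $(A,B)$, there are an orbit map $\iota$ and a set $E\subset\Gamma_q$ of positive measure such that $\iota(E)\subset A$ and $\|D_1\ind E\|_2^2\gg|E|$.
\end{theorem}

We deduce this from Theorem~\ref{thm:local} in Sections~\ref{sec:lift} and~\ref{sec:top}. It will be combined with the following result, proved in Section~\ref{sec:orbit}.

\begin{proposition}[Correlations along an orbit]\label{prop:orbit}
Let $P,Z$ be as in Proposition~\ref{prop:setup}, let $\iota$ be an orbit map, and let $\Phi:=F\circ\iota$. Suppose that there are non-zero $u,v\in L^2(\Gamma_q)$, supported on $x\in[Z,3Z]$, with
\begin{equation}\label{eq:trilinear}
\bigg|\int_{\Gamma_q}\Phi\cdot D_fu\cdot\overline{D_1v}\,\bigg|\gg\delta^3\|u\|_2\|v\|_2.
\end{equation}
Then the conclusion of Theorem~\ref{thm:general} holds.
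\end{proposition}

\subsection{Deduction of the Fourier uniformity estimate}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Proposition~\ref{prop:setup} and then Theorem~\ref{thm:global}. Put $\Phi:=F\circ\iota$, $v:=\ind E$ and $u:=\ind E/\Phi$. By \eqref{eq:elliott}, we have $\|u\|_2\le\tau^{-1}|E|^{1/2}$ and
$$\|\Phi\cdot D_fu-D_1v\|_1\le\int_E\frac1N\sum_{p\in\PP,\ p\nmid q}\bigg|\frac{f(p)\Phi(p\gamma)}{\Phi(\gamma)}-1\bigg|\,d\gamma\ll\frac{|E|}{C_0}.$$
Since $0\le D_1v\le1$, the left side of \eqref{eq:trilinear} is at least $\|D_1v\|_2^2-O(|E|/C_0)$. For large $C_0$, this is $\gg|E|\ge\tau\|u\|_2\|v\|_2$. Now apply Proposition~\ref{prop:orbit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $H>X$, use Davenport's estimate $\sup_\alpha|\sum_{n\le y}\lambda(n)e(n\alpha)|=o(y)$ from~\cite{Dav}. For $H\le X$, apply Theorem~\ref{thm:general} with a fixed $\delta$. When $f=\lambda$ and $\chi$ is fixed, the sum in \eqref{eq:pretend} is at least $(1/3-o(1))\log\log X$, uniformly for $|t|\le X^2$; see \cite[(1.12)]{MRT1}, applied at $X^2$. Hence $U(\lambda;X,H)<\delta$ for large $X$.
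\end{proof}

\part{Global structure theorem}

\section{Construction of a lifted configuration}\label{sec:lift}

Fix a configuration $(A,B)$, and take $\RR$ and $\pi_\omega$ from Theorem~\ref{thm:local}. We lift by $k:=\lceil2\log X/\log P\rceil$ primes simultaneously.

\begin{proposition}\label{prop:lift}
There are a product $R$ of $k$ distinct primes of $\PP$, and sets $A',B'\subset\Omega$ whose union $S'$ has finite positive measure, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $RA'\subset A$ and $RB'\subset B$;
\item $(R/r)\zeta\in\RR$ for all $\zeta\in S'$ and all primes $r\mid R$;
\item the edges of $(A',B')$ with label $p\nmid R$ have measure at least $|S'|/400$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\br=(r_1,\dots,r_k)$ range over tuples of distinct primes of $\PP$, and write $R=r_1\cdots r_k$. By the Chinese remainder theorem, $\zeta\mapsto((R/r_i)\zeta)_{i\le k}$ is a bijection from the $R$-lifts of a point $\omega$ to the tuples $(\xi_i)$ with $r_i\xi_i=\omega$. Define
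$$\Psi_\br(\zeta):=\prod_{i=1}^k\pi_{R\zeta}\big((R/r_i)\zeta\big)\quad\text{if }R\zeta\in S,\qquad\Psi_\br(\zeta):=0\quad\text{otherwise}.$$
Then $\sum_\br\sum_{R\zeta=\omega}\Psi_\br(\zeta)\le1$ for every $\omega\in S$. By \eqref{eq:unfold},
\begin{equation}\label{eq:mass}
\sum_\br\int\Psi_\br\le|S|\le33|A|.
\end{equation}

Take an edge $(\omega,p)$ as in (II), and raise the inequality there to the power $k$. By \eqref{eq:third}, the right side becomes $1-o(1)$. On expanding the left side, the terms with a repeated prime contribute at most $(k^2P^{-1/2})^{1/2}=o(1)$, by Cauchy--Schwarz and the last assertion of (II). Therefore
$$\sum_{\br:\,p\nmid R}\ \sum_{R\zeta=\omega}\sqrt{\Psi_\br(\zeta)\Psi_\br(p\zeta)}\ge1-o(1).$$
If $a_j,b_j\ge0$ each have sum at most $1$, then Cauchy--Schwarz gives
$$\Big(\sum\sqrt{a_jb_j}\Big)^2\le\sum\min(a_j,b_j)\sum\max(a_j,b_j)\le2\sum\min(a_j,b_j).$$
So the same double sum, with the minimum in place of the geometric mean, is at least $1/3$. Integrating over the edges in (II), we get
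\begin{equation}\label{eq:overlap}
\sum_\br\frac1N\sum_{p\in\PP,\ p\nmid R}\int\ind A(R\zeta)\ind B(pR\zeta)\min\big(\Psi_\br(\zeta),\Psi_\br(p\zeta)\big)\,d\zeta\ge\frac{|A|}{12}.
\end{equation}

For given $\br$ and $s>0$, let $S':=\{\Psi_\br>s\}$, and divide it into $A'$ and $B'$ according to whether $R\zeta$ lies in $A$ or $B$. Then (i) and (ii) hold. Integrating $|S'|$ over $s$ and summing over $\br$ gives the left side of \eqref{eq:mass}. Doing the same with the measure of the edges in (iii) gives the left side of \eqref{eq:overlap}. Since $12\cdot33<400$, some $\br$ and $s$ satisfy (iii) with $|S'|>0$.
\end{proof}

\section{Analysis of the lifted configuration}\label{sec:top}

Take $R,A',B'$ from Proposition~\ref{prop:lift}, and discard the edges whose label divides $R$. Note that $X^2\le R\le X^{2+\eta}$.

Delete all points of $S'$ that lie on fewer than $N/800$ edges, together with those edges, and repeat this countably many times. Call what remains the \emph{core}. By \eqref{eq:unfold}, the deleted edges have measure at most $|S'|/800$, so the edges of the core have measure at least $|S'|/800$. Since all degrees are finite, every point of the core lies on at least $N/800$ edges of the core.

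At most $M$ edges at a point share a label $p$. Indeed, multiplication by $R$ sends distinct $p$-lifts of a point of $B'$ to points with the same position and $1/p$-separated frequencies, and at most $M$ of these lie in $A$. So at least $2P^{1-\eta}$ distinct labels occur at every point of the core.

\subsection{Paths in the graph of local relations}

\begin{lemma}\label{lem:rational}
Every frequency of the core has the form $a/q+\beta$, where $(a,q)=1$, $q\le X^{11\eta}$ and $|\beta|\le X^{-1/2}$.
\end{lemma}

\begin{proof}
Cover $[RX^{2/3},3RX]$ by $O(X\log X)$ cells. For each such cell $J$ and prime $r\mid R$, fix arcs as in (I) above the cell $(r/R)J$. Colour each $\zeta=(z,\alpha)\in S'$ by recording a cell containing $z$ and, for each prime $r\mid R$, one of these arcs containing $(R/r)\alpha$. The number of colours is $O(XP^{3\eta k}\log X)$, so at most $X^{1+7\eta}$. By Lemma~\ref{lem:crt}, two points of the same colour have frequencies within $1/R$ of each other.

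Let $\ell$ be least with $P^{2\ell}\ge X^{1+10\eta}$, so that $(2P)^{2\ell}\le X^{1+11\eta}$. Fix $\zeta=(z,\alpha)$ in the core, and consider paths of length $2\ell$ in the core that start at $\zeta$ and have distinct labels. They give at least $P^{2\ell(1-\eta)}$ different sequences of labels. For such a path, let $u$ be the product of the labels on the $\ell$ steps from $A'$ to $B'$, and $v$ the product of the other $\ell$ labels. Then $(u,v)=1$, and the endpoint $\zeta'$ satisfies $u\zeta=v\zeta'$. Each pair $u,v$ comes from at most $\ell!^2\le P^{2\ell\eta}$ sequences. So there are at least $P^{2\ell(1-2\eta)}>X^{1+7\eta}$ different ratios $u/v$.

Hence two paths with $u_1/v_1\ne u_2/v_2$ end at points $(z_1,\alpha_1)$ and $(z_2,\alpha_2)$ of the same colour. Put $d:=u_1v_2-u_2v_1\ne0$. Since the numbers $z_j=zv_j/u_j$ lie in one cell, $|d|\le(2P)^{2\ell}/X\le X^{11\eta}$. Since $u_j\alpha=v_j\alpha_j$ in $\R/\Z$,
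$$\|d\alpha\|=\|v_1v_2(\alpha_1-\alpha_2)\|\le X^{1+11\eta}/R\le X^{-1/2}.$$
The lemma follows, with $q$ a divisor of $d$.
\end{proof}

\subsection{Extraction of a global formula}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Distinct fractions with denominator at most $X^{11\eta}$ are $X^{-22\eta}$-separated, so the representation in Lemma~\ref{lem:rational} is unique. Give the core point $(z,a/q+\beta)$ the coordinates
$$q,\qquad T:=z\beta,\qquad(x,a):=(z/R,a)\in\Gamma_q.$$
Then $|T|\le3RX^{1/2}\le X^3$ and $dz\,d\beta=dT\,dx/x$. Multiplication by $R$ sends this point to $\iota(x,a)$, where $\iota$ is the orbit map with parameters $q,R,T$.

Consider an edge of the core from $(z,a/q+\beta)$ to $(z/p,a'/q'+\beta')$. We have $\|pa/q-a'/q'\|\le3PX^{-1/2}$, which forces $a'/q'=pa/q$ in $\R/\Z$ and $\beta'=p\beta$. If $p\nmid q$, the edge therefore preserves $q$ and $T$, and acts on $\Gamma_q$ by $\gamma\mapsto p\gamma$. The edges with $p\mid q$ have measure at most $|S'|(\log X)/N$, so the others have measure at least $|S'|/1000$.

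For each $q$ and $T$, let $E,E'\subset\Gamma_q$ correspond to the core points of $A'$ and $B'$ with these coordinates. By Fubini's theorem, we can choose $q$ and $T$ so that
$$\int_{E'}D_1\ind E\ge\frac{|E|+|E'|}{1000}>0.$$
Then $\iota(E)\subset A$, and Cauchy--Schwarz gives $\|D_1\ind E\|_2\ge|E|^{1/2}/500>0$.
\end{proof}

\part{Local structure theorem}

\section{Proof of the local structure theorem}\label{sec:local}

In this section $p,r,s$ denote primes of $\PP$. For $\xi\in\Omega$, define
$$\rho(\xi):=\frac1N\#\{r:r\xi\in S\},\qquad\rho_p(\xi):=\frac1N\#\{r\ne p:r\xi\in S\},$$
and set
$$\RR:=\{\xi:\rho(\xi)>P^{-\eta}\},\qquad w(\xi):=\max\Big(0,\ 1+\frac{\log\rho(\xi)}\Lambda\Big).$$
Thus $0\le w\le1$, and $w$ vanishes outside $\RR$. We shall take $\pi_\omega$ proportional to $w^2$.

\subsection{Rigidity}
The basic fact is that a point rarely has two popular lifts by the same prime.

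\begin{lemma}\label{lem:collision}
Let $K_p(\omega):=\sum\rho_p(\xi)\rho_p(\xi')$, summed over ordered pairs of distinct $p$-lifts $\xi,\xi'$ of $\omega$. Then $\EE_p\int_\Omega K_p\le P^{-1/2}|S|$. Consequently,
\begin{equation}\label{eq:rich}
\int_\RR\rho\le2|S|\qquad\text{and}\qquad|\RR|\le2P^\eta|S|.
\end{equation}
\end{lemma}

\begin{proof}
Write $\xi'=\xi+a/p$. Applying \eqref{eq:unfold} first for $p$ and then for $r$, we get
$$\sum_p\int_\Omega K_p=\frac1{N^2}\sum_{r,s}\int_S\ \sum_{r\xi=\omega}\ \sum_{p\ne r,s}\ \sum_{a=1}^{p-1}\ind S\big(s(\xi+a/p)\big)\,d\omega.$$
Fix $r,s$ and $\omega=(x,\alpha)$. The points $s(\xi+a/p)$ are
$$\Big(\frac{rx}s,\ \frac{s\alpha}r+\frac{sb}r+\frac{sa}p\Big),\qquad0\le b<r.$$
If $r\ne s$, different triples $(b,p,a)$ give different frequencies, and these are $(2P)^{-3}$-separated. By Definition~\ref{def:config}(i), the integrand is at most $M$. If $r=s$, the same holds for each fixed $b$, so the integrand is at most $2PM$. The total is at most $(1+2P/N)M|S|$, which gives the first claim.

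Let $n_p(\omega)$ be the number of $p$-lifts of $\omega$ in $\RR$. Since $\rho_p\ge P^{-\eta}/2$ on $\RR$, we have $n_p\le1+n_p(n_p-1)\le1+4P^{2\eta}K_p$. Hence $\int_\RR\rho=\EE_p\int_Sn_p\le2|S|$, and the bound for $|\RR|$ follows.
\end{proof}

\subsection{Variation along edges}
For an edge $(\omega,p)$ of $(A,B)$, put
$$\Delta(\omega,p):=\frac1N\sum_{r\ne p}\ \sum_{r\xi=\omega}|w(\xi)-w(p\xi)|^2.$$

\begin{lemma}\label{lem:energy}
The integral of $\Delta$ over all edges is at most $5\Lambda^{-2}|S|$.
\end{lemma}

\begin{proof}
If $r\xi=\omega$ and $(\omega,p)$ is an edge, then both $r\xi$ and $r(p\xi)$ lie in $S$. By \eqref{eq:unfold}, the integral is therefore at most $\EE_p\int_\Omega I_p$, where
$$I_p(\xi):=\min\big(\rho_p(\xi),\rho(p\xi)\big)\,|w(\xi)-w(p\xi)|^2.$$
Write $\rho^*:=\rho\ind\RR$. Since $a\log^2(b/a)\le b$ for $0<a\le b$, and $w$ vanishes outside $\RR$,
\begin{equation}\label{eq:log}
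I_p(\xi)\le\Lambda^{-2}\big(\rho^*(\xi)+\rho^*(p\xi)\big).
\end{equation}

Among the $p$-lifts of each point, call one that maximises $\rho_p$ \emph{principal}, breaking ties by the least frequency in $[0,1)$. Consider first those $\xi$ that are principal or have $p\xi\notin\RR$. By \eqref{eq:log}, \eqref{eq:unfold} and \eqref{eq:rich}, they contribute at most $2\Lambda^{-2}\int\rho^*\le4\Lambda^{-2}|S|$.

For the remaining $\xi$, use $I_p(\xi)\le\rho_p(\xi)$. Let $\Sigma$ be the sum of $\rho_p$ over the non-principal $p$-lifts of a point $\zeta$. Omitting any one lift leaves a sum of at least $\Sigma$, so $K_p(\zeta)\ge\Sigma^2$. By Cauchy--Schwarz and Lemma~\ref{lem:collision}, the remaining contribution is at most
$$\EE_p\int_\RR K_p^{1/2}\le\big(2P^\eta|S|\cdot P^{-1/2}|S|\big)^{1/2}\le\Lambda^{-2}|S|.\qedhere$$
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
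We first prove (I). Fix a cell $J$ and, for each $r$, fix at most $M$ arcs covering the frequencies of $S$ above the cell $J/r$. A point $(z,\beta)\in\RR$ with $z\in J$ gives at least $P^{-2\eta}N^2/2$ quadruples consisting of primes $r\ne s$ and arcs containing $r\beta$ and $s\beta$. There are at most $N^2M^2$ quadruples in all. By Lemma~\ref{lem:crt}, two points sharing a quadruple have frequencies less than $1/(2P^2)$ apart. So a maximal $1/(2P^2)$-separated set of such $\beta$ has at most $2M^2P^{2\eta}\le P^{3\eta}$ elements. This proves (I). In particular, a point has at most $P^{3\eta}$ $r$-lifts in $\RR$, for each $r$.

For $\omega\in S$, define $m(\omega)\ge0$ and $\pi_\omega$ by
$$m(\omega)^2:=\frac1N\sum_r\sum_{r\xi=\omega}w(\xi)^2,\qquad\pi_\omega(\xi):=\frac{w(\xi)^2}{Nm(\omega)^2},$$
with $\pi_\omega:=0$ if $m(\omega)=0$.

For $\zeta\in B$, let $Nd(\zeta)$ be the number of edges at $\zeta$. On $A$ we have $\rho\ge1/2$, and so $w^2\ge1/2$. Hence $m(\zeta)^2\ge d(\zeta)/2$. The edges have total measure at least $|A|/2$. By \eqref{eq:unfold}, those with $d(p\omega)<1/200$ have measure at most $|B|/200\le|A|/6$. Lemma~\ref{lem:energy} and Markov's inequality now give a set of edges, of measure at least $|A|/4$, on which
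$$m(p\omega)\ge1/20\qquad\text{and}\qquad\Delta(\omega,p)\ll\Lambda^{-2}.$$

Fix such an edge. The mass of the $r$-lifts under $\pi_{p\omega}$ is at most $400P^{3\eta}/N\le P^{-1/2}$. Put $a:=m(\omega)$, $b:=m(p\omega)$ and $c:=N^{-1}\sum_{r\ne p}\sum_{r\xi=\omega}w(\xi)w(p\xi)$. The terms $r=p$ contribute at most $P^{3\eta}/N$ to each of $a^2$ and $b^2$. Thus
$$(a-b)^2+2(ab-c)=a^2+b^2-2c\le\Delta(\omega,p)+2P^{3\eta}/N\ll\Lambda^{-2}.$$
Both terms on the left are non-negative, by Cauchy--Schwarz. It follows that $a\gg1$ and $c/(ab)\ge1-O(\Lambda^{-2})$, which is (II).
\end{proof}

\part{Analytic estimates}

\section{Existence of local relations}\label{sec:setup}

We prove Proposition~\ref{prop:setup}. Let $P_0<P_1$ be the least and greatest powers of two in the range \eqref{eq:Prange}. Define the level sets
$$L(Z,\tau):=\{(x,\alpha)\in\Omega:Z\le x\le3Z,\ |F(x,\alpha)|\ge\tau\}.$$

\subsection{Choice of a level set}
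The upper bound sieve shows that $O(X\delta^2\log\delta^{-1})$ integers $n\le3X$ have $\nu(n)\le1$. Also, $O(X^{1-\delta^2})$ of them are divisible by the square of a prime of $\QQ$. Hence $U(g;X,H)\ge\delta/2$. Since $\int_0^\infty W(n/y)\,dy=n$, for $X\le x<2X$ we have
$$\sum_{x\le n<x+H}g(n)e(n\alpha)=\int_x^{x+H}F(y,\alpha)\,dy+O(\delta^2H).$$
So $F^*(x):=\sup_\alpha|F(x,\alpha)|$ satisfies $\int_X^{3X}F^*\gg\delta X$.

Let $\Theta X$ be the supremum over $\tau>0$ of $\tau^2|\{x\in[X,3X]:F^*(x)\ge2\tau\}|$. Then
$$\int_X^{3X}F^*\ll X\int_0^\infty\min(1,\Theta/\tau^2)\,d\tau\ll X\sqrt\Theta,$$
so $\Theta\gg\delta^2$. Any $\tau_0$ attaining at least half the supremum has $\tau_0\gg\delta$. By Bernstein's inequality for trigonometric polynomials, $|F(x,\cdot)|\ge F^*(x)/2$ on an arc of length $\gg Y/X$. Therefore $\tau_0^2|L(X,\tau_0)|\gg\delta^2Y$.

Start from $(Z,\tau)=(X,\tau_0)$. As long as some $Z'\in[Z/P_1,Z]$ has $|L(Z',\tau/2)|>8|L(Z,\tau)|$, replace $(Z,\tau)$ by $(Z',\tau/2)$. Each step at least doubles $\tau^2|L(Z,\tau)|$, which is $O(Y)$ by \eqref{eq:Fbounds}. So the process stops after $j$ steps, where $2^j\ll\delta^{-2}$. We end with $Z\ge XH^{-1/4}$, $\tau\gg\delta^3$ and a set $L:=L(Z,\tau)$ such that
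\begin{equation}\label{eq:stop}
\tau^2|L|\gg\delta^2Y,\qquad|L(Z',\tau/2)|\le8|L|\quad\text{for all }Z'\in[Z/P_1,Z].
\end{equation}

Suppose that $|F(x,\alpha)|\ge\tau/2$ for some $x$ in a cell with left endpoint $x_0\ge XH^{-1/2}$. By \eqref{eq:Fbounds}, $|F(x_0,\alpha)|\ge\tau/4$. The large sieve inequality gives $\sum_j|F(x_0,\alpha_j)|^2\ll1$ for any $Y/x_0$-separated frequencies $\alpha_j$. So these $\alpha$ are covered by $O(\tau^{-2})$ arcs of length $2Y/x_0$. In particular,
\begin{equation}\label{eq:thin}
\text{above such a cell, the frequencies of $\{|F|\ge\tau/2\}$ lie in $M$ arcs of length $P_1^{-10}$.}
\end{equation}

\subsection{Choice of the primes}
Let $\omega=(x,\alpha)\in L$ and let $p\in(P_0,P_1]$ be prime. By orthogonality,
$$\sum_{a=0}^{p-1}F(x,\alpha+a/p)=\sum_m\frac{g(pm)}mW\Big(\frac{pm}x\Big)e(pm\alpha)=f(p)F(p\omega)+O(1/p),$$
where the error comes from the terms with $p\mid m$. Write $e_p(\omega):=|f(p)F(p\omega)-F(\omega)|$. By Cauchy--Schwarz,
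\begin{equation}\label{eq:ep}
\frac{e_p(\omega)^2}p\ll\sum_{a=1}^{p-1}|F(x,\alpha+a/p)|^2+\frac1{p^3}.
\end{equation}

Fix $x$, and let $L_x$ be the fibre of $L$ above it. We claim that, after removing at most $2M^2$ primes, the translates $L_x+a/p$ with $1\le a<p$ are pairwise disjoint. Indeed, an intersection gives a non-zero fraction $a/p-a'/p'\in L_x-L_x$ whose reduced denominator is $p$ or $pp'$. By \eqref{eq:thin}, the set $L_x-L_x$ contains at most $M^2$ such fractions, and we remove the primes dividing their denominators.

Use $e_p\ll1$ for the removed primes, and \eqref{eq:ep} for the others. By disjointness, \eqref{eq:Fbounds} and \eqref{eq:stop},
$$\sum_{P_0<p\le P_1}\frac1p\int_Le_p^2\ll\int_Z^{3Z}\!\!\int_0^1|F|^2\,d\alpha\,dx+\frac{M^2|L|}{P_0}\ll\delta^{-2}\tau^2|L|.$$
On the other hand, $\sum_{P_0<p\le P_1}1/p\gg\eps\log\log X\ge C_0^2\delta^{-2}$. So some dyadic block $(P,2P]\subset(P_0,P_1]$ satisfies $\int_L\EE_{p\in\PP}e_p^2\ll\tau^2|L|/C_0^2$. By Markov's inequality and Cauchy--Schwarz, \eqref{eq:elliott} holds on a set $A\subset L$ with $|A|\ge|L|/2$.

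Finally, put $B:=L(Z/(2P),\tau/2)\cup L(Z/P,\tau/2)$. By \eqref{eq:stop}, $|B|\le16|L|\le32|A|$. If $C_0$ is large, each $\omega\in A$ has $e_p(\omega)\le\tau/2$ for at least half of the primes $p\in\PP$, and for these $p\omega\in B$. In view of \eqref{eq:thin}, the pair $(A,B)$ is a configuration. \qed

\section{Correlations along an orbit}\label{sec:orbit}

We prove Proposition~\ref{prop:orbit}. The dual group of $\Gamma_q$ consists of the pairs $(\chi,t)$, with $\chi$ a character modulo $q$ and $t\in\R$. We give it counting measure times $dt/2\pi$, and write $\widehat u(\chi,t):=\int_{\Gamma_q}u(x,a)\overline\chi(a)x^{-it}$.

\subsection{Factorisation}
Put $Z_0:=Z/(2P)\ge XH^{-1/3}$. The integral in \eqref{eq:trilinear} involves only $x\in[Z_0,6Z_0]$, and hence only the values $g(n)$ with $n\in[Z_0,7Z_0]$. Let $\QQ_i:=\QQ\cap(2^i,2^{i+1}]$. In \eqref{eq:g}, keep only those terms with $\ell_1\in\QQ_i$, $\ell_2\in\QQ_j$ and $Z_0/4\le2^{i+j}m\le7Z_0$, for some $i,j$. This does not change $g$ on $[Z_0,7Z_0]$. From now on, $g$ and $\Phi$ denote the truncated functions. Thus \eqref{eq:trilinear} still holds, $g$ is $1$-bounded and supported on $n\asymp Z_0$, and $\Phi$ is bounded and compactly supported.

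Let $c_\chi(n):=\EE_{a\in(\Z/q\Z)^\times}\overline\chi(a)e(nRa/q)$. The primes $\ell\in\QQ$ exceed $q$, so $c_\chi(\ell n)=\chi(\ell)c_\chi(n)$. The substitution $y=n/x$ gives
\begin{equation}\label{eq:factor}
\widehat\Phi(\chi,t)=V(t)\sum_n\frac{g(n)c_\chi(n)}{n^{1+it}}=V(t)\sum_{i,j}Q_i(\chi,t)Q_j(\chi,t)G_{ij}(\chi,t),
\end{equation}
where there are $O(\log^2X)$ pairs $i,j$, and
\begin{gather*}
V(t):=\int W(y)e(Ty)y^{it}\,\frac{dy}y,\qquad Q_i(\chi,t):=\sum_{\ell\in\QQ_i}\frac{f(\ell)\chi(\ell)}{\ell^{1+it}},\\
G_{ij}(\chi,t):=\sum_{Z_0/4\le2^{i+j}m\le7Z_0}\frac{f(m)c_\chi(m)}{(\nu(m)+1)(\nu(m)+2)\,m^{1+it}}\ll1.
\end{gather*}
We have
\begin{equation}\label{eq:V}
V(t)\ll\min\big(1,\ Y|t|^{-1/2},\ X^6t^{-2}\big).
\end{equation}
The second bound is van der Corput's second derivative test: the phase $2\pi Ty+t\log y$ has second derivative $-t/y^2$, and $W(y)/y$ has total variation $O(Y)$. The third follows by integrating $y^{it}$ by parts twice, since $|T|+Y\ll X^3$.

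\subsection{Restriction to the large spectrum}
The operator $D_h$ is the Fourier multiplier with symbol $\EE_{p\in\PP}h(p)\overline\chi(p)p^{it}$. Let $\TT$ be the set of $(\chi,t)$ at which the symbol of $D_1$ or $D_f$ has modulus greater than $1/\log X$.

This set is sparse. The mean value theorem for Dirichlet polynomials \cite[Theorem~9.1]{IK} states that $\int_{-U}^U|\sum_{n\le K}a_nn^{it}|^2dt\ll(U+K)\sum|a_n|^2$. With $k:=\lceil7\log X/\log P\rceil$ and any $1$-bounded coefficients $b_p$, it gives
$$\int_{|t|\le X^7}\big|\EE_{p\in\PP}\,b_pp^{it}\big|^{2k}dt\ll(2P)^k\,k!\,N^{-k}\le(\log X)^{2k}.$$
Now apply Markov's inequality and sum over $\chi$. If $\UU$ is any translate of $\TT$ or of its reflection, we obtain
\begin{equation}\label{eq:sparse}
|\UU\cap\{|t|\le X^7\}|\ll q(\log X)^{4k}=o(X^{12\eta}).
\end{equation}

Let $u_1$ and $v_1$ be obtained from $D_fu$ and $D_1v$ by restricting their Fourier transforms to $\TT$. Then $\|u_1\|_2\le\|u\|_2$ and $\|D_fu-u_1\|_2\le\|u\|_2/\log X$, and likewise for $v$. Since $\Phi\ll1$, the bound \eqref{eq:trilinear} yields
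$$\delta^3\|u\|_2\|v\|_2\ll\bigg|\int\Phi u_1\overline{v_1}\bigg|=\bigg|\int_\TT\int_\TT\widehat\Phi(\sigma-\sigma')\,\widehat{u_1}(\sigma')\,\overline{\widehat{v_1}(\sigma)}\,d\sigma'\,d\sigma\bigg|,$$
where the dual group is written additively. By Schur's test, one of the sets $\UU$ above satisfies
\begin{equation}\label{eq:schur}
\int_\UU|\widehat\Phi|\gg\delta^3.
\end{equation}

\subsection{From long sums to pretentiousness}
By \eqref{eq:factor} and \eqref{eq:V}, the range $|t|>X^7$ contributes $O(q/X)$ to \eqref{eq:schur}. On the rest of $\UU$, the bound \eqref{eq:sparse} and Lemma~\ref{lem:primes} give $\int|Q_i|^2\ll\delta^{-9}(\log X)^{-2}$ for each $i$. So Cauchy--Schwarz and \eqref{eq:factor} show that
$$\delta^3\ll\delta^{-9}\sup_{i,j,\chi,t}|V(t)G_{ij}(\chi,t)|.$$
Hence there are $i,j,\chi,t$ with $|V(t)|\gg\delta^{12}$ and $|G_{ij}(\chi,t)|\gg\delta^{12}$. By \eqref{eq:V}, the first bound gives $|t|\ll\delta^{-24}Y^2=\delta^{-28}X^2/H^2$.

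In the second bound, insert the definition of $c_\chi$ and the identity
$$\frac1{(\nu+1)(\nu+2)}=\int_0^1z^\nu(1-z)\,dz.$$
By the triangle inequality and partial summation, there are $z\in[0,1]$, $\alpha\in\R$ and $y\in[X^{1/3},X]$ such that the $1$-bounded multiplicative function $h(m):=f(m)z^{\nu(m)}m^{-it}$ satisfies
$$\bigg|\sum_{m\le y}h(m)e(m\alpha)\bigg|\ge\delta^{13}y.$$
Apply Lemma~\ref{lem:long} with $\kappa=\delta^{13}$, obtaining a character and a real number $t'$. For $p\le X^{\delta^2}$ we have $h(p)=f(p)p^{-it}$, and the primes in $(X^{\delta^2},X]$ have reciprocal sum $O(\log\delta^{-1})$. So \eqref{eq:pretend} holds for this character, with $t'-t$ in place of $t$. \qed

\appendix

\section{Two standard estimates}

The first is a Halász--Montgomery inequality for primes, of the kind found in~\cite{MR} and \cite[Lemma~6.6]{MRTTZ}. We use Vinogradov's estimate in the form \cite[Theorem~2]{Ford}: for an integer $L\ge2$, and for $L\le|t|$, $0<\theta\le1$ and $L<L'\le2L$,
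\begin{equation}\label{eq:ford}
\sum_{L<n\le L'}(n+\theta)^{it}\ll L\exp\bigg(-\frac{(\log L)^3}{134(\log|t|)^2}\bigg).
\end{equation}

\begin{lemma}\label{lem:primes}
Let $q\le X^{11\eta}$, and let $\UU$ be a set of pairs $(\chi,t)$, with $\chi$ modulo $q$ and $|t|\le X^7$, of measure at most $X^{12\eta}$. If $X^{\delta^2}/2\le K\le X$ and the coefficients $a_\ell$ are $1$-bounded, then
$$\int_\UU\bigg|\sum_{\substack{K<\ell\le2K\\ \ell\text{ prime}}}\frac{a_\ell\chi(\ell)}{\ell^{1+it}}\bigg|^2\ll\frac1{\delta^9(\log X)^2}.$$
\end{lemma}

\begin{proof}
Let $z:=X^{\delta^7}$. Take the Selberg sieve $s(n)=(\sum_{d\mid n,\ d\le z}\vartheta_d)^2$, where $\vartheta_1=1$, $|\vartheta_d|\le1$, and $s$ has mean value at most $1/\log z$. It equals $1$ at the primes in $(K,2K]$.

For $k\le qz^2$ and $|t|\le2X^7$, there is an absolute $c>0$ such that
$$\sum_{\substack{K<n\le2K\\ n\equiv a\ (\mathrm{mod}\ k)}}n^{it}=\frac1k\int_K^{2K}y^{it}dy+O(KX^{-c\delta^6}).$$
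If $|t|\le K/k$, this holds with error $O(1)$ by \cite[Lemma~4.8]{Tit}. Otherwise the main term is $O(1)$, and \eqref{eq:ford} applies with $L=\lfloor K/k\rfloor\ge X^{\delta^2/2}$. Expanding $s$ and splitting into residue classes, we get
\begin{equation}\label{eq:kernel}
\sum_{K<n\le2K}s(n)\chi(n)n^{it}=\mu_\chi\int_K^{2K}y^{it}dy+O(qz^2KX^{-c\delta^6}),
\end{equation}
where $\mu_\chi$ is the mean value of $s\chi$. This is zero for non-principal $\chi$, and lies in $[0,1/\log z]$ for principal $\chi$.

Let $b\in L^2(\UU)$, extended by zero, and put $b_\chi(y):=\int b(\chi,t)y^{-it}dt$. Insert the weight $s$, expand the square and apply \eqref{eq:kernel}:
$$\sum_{\substack{K<\ell\le2K\\ \ell\text{ prime}}}\Big|\sum_\chi\chi(\ell)b_\chi(\ell)\Big|^2\ll\frac1{\log z}\sum_\chi\int_K^{2K}|b_\chi(y)|^2dy+qz^2KX^{-c\delta^6}\|b\|_1^2\ll\frac{K\|b\|_2^2}{\delta^7\log X}.$$
The last step uses Plancherel's theorem, the bound $\|b\|_1^2\le X^{12\eta}\|b\|_2^2$, and $23\eta+2\delta^7\le c\delta^6/2$. The lemma follows by duality, since $\sum_\ell\ell^{-2}\ll1/(K\delta^2\log X)$.
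\end{proof}

The second estimate combines two classical theorems about a $1$-bounded multiplicative function $h$. Montgomery and Vaughan \cite[Corollary~1]{MV} proved that if $(a,k)=1$, $|\alpha-a/k|\le k^{-2}$ and $2\le U\le k\le y/U$, then
\begin{equation}\label{eq:MV}
\frac1y\sum_{n\le y}h(n)e(n\alpha)\ll\frac1{\log y}+\frac{(\log U)^{3/2}}{U^{1/2}}.
\end{equation}
Halász's theorem \cite[Corollary~III.4.12]{Ten} gives, for $y,U\ge2$,
\begin{equation}\label{eq:halasz}
\frac1y\sum_{n\le y}h(n)\ll\frac{1+m}{e^m}+\frac1{U^{1/2}},\qquad m:=\min_{|t|\le U}\sum_{p\le y}\frac{1-\operatorname{Re}(h(p)p^{it})}p.
\end{equation}

\begin{lemma}\label{lem:long}
Let $y$ be large, and let $\kappa\ge(\log\log y)^{-10}$ be less than a small absolute constant. If $h$ is $1$-bounded and multiplicative, and $|\sum_{n\le y}h(n)e(n\alpha)|\ge\kappa y$, then
$$\sum_{p\le y}\frac{1-\operatorname{Re}(h(p)\chi(p)p^{it'})}p\ll\log\kappa^{-1}$$
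for some character $\chi$ of modulus at most $\kappa^{-3}$ and some $|t'|\le\kappa^{-21}$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem, there is a reduced fraction $a/k$ with $k\le\kappa^3y$ and $|\alpha-a/k|\le1/(k\kappa^3y)$. By \eqref{eq:MV} with $U=\kappa^{-3}$, we must have $k<\kappa^{-3}$. Partial summation then gives $y'\le y$ with $|\sum_{n\le y'}h(n)e(an/k)|\gg\kappa^4y$.

Write $n=dn'$, where $d\mid k^\infty$ and $(n',k)=1$. Expand $e(adn'/k)$ in characters of $n'$ modulo $k$; the coefficients are $1$-bounded. There are at most $k$ characters, and $\sum_{d\mid k^\infty}d^{-1/2}\ll k$. So for some $d$ and $\chi$,
$$\bigg|\sum_{n\le y'/d}h(n)\chi(n)\bigg|\gg\frac{\kappa^{10}y}{\sqrt d}\ge\kappa^{10}\frac{y'}d.$$
Comparison with the trivial bound gives $d\ll\kappa^{-20}$, and then $y'/d\gg\kappa^{20}y$. Apply \eqref{eq:halasz} to $h\chi$ with $U=\kappa^{-21}$. The primes in $(y'/d,y]$ contribute $O(1)$.
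\end{proof}

\end{document}
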